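\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thms}{Theorem}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\vis}{vis}
\DeclareMathOperator{\wt}{wt}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ca}{\mathsf C}
\newcommand{\E}{\mathcal E}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\te}{\theta}
\numberwithin{equation}{section}

\title{Rates of decay for individual linear and curved \\ projections of the four-corner Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Favard length and the Favard curve length are averages of lengths of projections. For the $n$th generation $K_n$ of the four-corner Cantor set, we estimate the projections one at a time. Every curved projection of $K_n$ has length between $n^{-1}(\log n)^{-C}$ and $n^{-c}$. This includes the visibility of $K_n$ from each point outside the Cantor set, where the earlier bounds were $4^{-\eps n}$ and $(\log n)^{-c}$. Linear projections obey a power law for every irrational slope that is not a Liouville number. Outside an explicit set of slopes of Hausdorff dimension zero, their length lies between constant multiples of $n^{-1}$ and $n^{-1}\log n$.
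\end{abstract}

\maketitle

\section{Introduction}

Suppose that Buffon's needle is dropped near a planar set $E$, and that its direction is known in advance. The chance of a hit is then proportional to the length of one orthogonal projection of $E$. Averaging over the direction gives the {\bf Favard length} $\Fav(E)$. Something similar happens when the needle is replaced by the graph of a function $\varphi$. The translate of the graph by $(\alpha,\beta)$ meets $E$ exactly when $\beta\in\Phi_\alpha(E)$, where
$$\Phi_\alpha(x,y)=y-\varphi(x-\alpha).$$
Integrating the lengths of these {\bf curve projections} in $\alpha$, for an arc of the graph, gives the Favard curve length of Cladek, Davey and Taylor \cite{CDT}. We always assume that $\varphi:\R\to\R$ has a bi-Lipschitz derivative. Up to exchanging the axes, the curves of \cite{CDT} are finite unions of arcs of such graphs.

The standard test case is the four-corner Cantor set. Put $\Ca_0=[0,1]$, $\Ca_{n+1}=\frac14\Ca_n\cup(\frac34+\frac14\Ca_n)$ and $\Ca=\bigcap\Ca_n$. Then $K_n=\Ca_n\times\Ca_n$ consists of $4^n$ squares of side $4^{-n}$, the squares of generation $n$, and $K=\Ca\times\Ca$. Let $\mu$ be the probability measure on $K$ that gives each of these squares mass $4^{-n}$. We write $|\cdot|$ for length, $\|x\|$ for the distance from $x$ to $\Z$, $X\lesssim Y$ for $X\le CY$, and $X\simeq Y$ for $X\lesssim Y\lesssim X$.

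The averages are known to decay polynomially. Bateman and Volberg \cite{BV} and Nazarov, Peres and Volberg \cite{NPV} proved, respectively, the two bounds
$$n^{-1}\log n\lesssim\Fav(K_n)\lesssim_\eps n^{\eps-1/6},$$
and Marshall \cite{Ma} improved the upper exponent. The Favard curve length was placed between $n^{-1}$ and $n^{\eps-1/6}$ in \cite{CDT}. Averages over other nonlinear families are treated in \cite{BT,LMT}.

Much less is known about a single projection. Let $\pi_\te(x,y)=x+\te y$. For irrational $\te$, the work of Kenyon \cite{Ke} and of Lagarias and Wang \cite{LW} shows that $|\pi_\te K_n|\to0$. Hochman's theorem \cite{H} shows that $\pi_\te K$ has dimension one, whence $|\pi_\te K_n|\gtrsim_\eps4^{-\eps n}$. The best studied nonlinear example is the {\bf visibility} $\vis(a,E)$, the measure of the set of directions of rays from $a$ that meet $E$. Simon and Solomyak \cite{SS} proved that $K$ is invisible from every point. The strongest quantitative form of this that we know is in \cite{BLZ}, where the lower bound rests on Hochman's work.

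\begin{thms}[Bond, \L aba, Zahl]
There is $c>0$ such that for $a\notin K$, $\eps>0$ and large $n$,
$$4^{-\eps n}\lesssim\vis(a,K_n)\lesssim(\log n)^{-c}.$$
\end{thms}

We replace both sides by powers of $n$, and we do so for every map whose level sets turn.

\begin{defn}[Curved projections]
Let $\Phi:[0,1]^2\to\R$ have a Lipschitz, nowhere vanishing gradient. Its {\em slope} is
$$\vartheta_\Phi=\frac{\min(|\partial_1\Phi|,|\partial_2\Phi|)}{\max(|\partial_1\Phi|,|\partial_2\Phi|)}\in[0,1].$$
For $0<s\le1$, we call $\Phi$ {\em $s$-curved} if $\mu\{\vartheta_\Phi\in J\}\lesssim|J|^s$ for all intervals $J$.
\end{defn}

\begin{thm}[Bounds for every curved projection]\label{curved}
If $\Phi$ is $s$-curved, then there is $C>0$ such that for $n\ge2$,
$$n^{-1}(\log n)^{-C}\lesssim|\Phi(K_n)|\lesssim n^{-s/(20+4s)}.$$
Moreover, for each $\eps>0$ there is $G\subset K$ with $\mu(G)>1-\eps$ such that the squares of generation $n$ meeting $G$ have an image of length $\lesssim_\eps n^{-1}\log n$.
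\end{thm}

\begin{cor}[Visibility, distances and products]\label{examples}
For large $n$, each of the following quantities is $\gtrsim n^{-1}(\log n)^{-C}$ and $\lesssim n^{-1/44}$:
\begin{enumerate}
\item $|\Phi_\alpha(K_n)|$, for every $\alpha\in\R$;
\item $\vis(a,K_n)$, for every $a\notin K$;
\item the length of the distance set $\{|z-a|:z\in K_n\}$, for every $a\in\R^2$;
\item the length of the product set $\{xy:x,y\in\Ca_n\}$.
\end{enumerate}
The constants may depend on $\varphi$, $\alpha$ and $a$.
\end{cor}

For curve projections we find the exact exponent, and the dimension of the set where it fails.

\begin{thm}[The exponent of a curve projection]\label{exact}
For all $\alpha$ outside a set of Hausdorff dimension $1/2$, we have $|\Phi_\alpha(K_n)|\lesssim_\alpha n^{-1}\log n$, and hence $|\Phi_\alpha(K_n)|=n^{-1+o(1)}$. There is a translate of $\Ca$, a set of dimension $1/2$, on which $|\Phi_\alpha(K_n)|\gtrsim n^{-1/2}$.
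\end{thm}

These results come from two theorems on a single linear projection. The first says that a long projection must have a nearly rational slope. By symmetry and \eqref{rescale} below, all nonzero slopes reduce to the stated range.

\begin{thm}[Inverse theorem]\label{inverse}
There is an absolute constant $C$ with the following property. If $\te\in[1/4,1]$ and $|\pi_\te K_n|\ge\eps$, then some integer $1\le q\le C\eps^{-2}$ satisfies
$$\|q\te\|\le C\eps^{-3}n^{-1/4}.$$
In particular, if $\|q\te\|\gtrsim q^{-\omega}$ for all $q\ge1$, then $|\pi_\te K_n|\lesssim n^{-1/(12+8\omega)}$.
\end{thm}

For example, $|\Ca_n+\sqrt2\,\Ca_n|\lesssim n^{-1/20}$. Some arithmetic hypothesis is needed, since $\pi_{1/2}K_n=[0,3/2]$ for all $n$. Under a stronger hypothesis we obtain the sharp exponent.

\begin{defn}[Non-resonant slopes]
The {\em weight} $\wt(p)$ of an integer $p$ is the least number of terms $\pm4^j$, $j\ge0$, with sum $p$. For $0<\kappa\le1$, let $\Theta_\kappa$ be the set of $\te\in[0,1]$ such that
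$$\wt(p)+\wt(q)\ge\kappa\log_4q\qquad\text{whenever }q\ge1\text{ and }|q\te-p|<1.$$
A slope is {\em non-resonant} if it lies in some $\Theta_\kappa$.
\end{defn}

\begin{thm}[The exponent of a linear projection]\label{sharp}
All $\te\in[0,1]$ outside a set of Hausdorff dimension zero are non-resonant. For $\te\in\Theta_\kappa$ and $n\ge2$,
$$n^{-1}\lesssim|\pi_\te K_n|\lesssim n^{-1}\log n,$$
with constants depending only on $\kappa$.
\end{thm}

Some gaps remain. We do not remove the logarithm in Theorem \ref{sharp}, and we cannot decide whether a number such as $1/\sqrt2$ is non-resonant. The exponent $1/44$ has not been optimized. By Theorem \ref{exact} it cannot exceed $1/2$ in part (1) of the corollary, but we expect the true exponent for visibility to be $1$.

Section \ref{S2} contains the reductions and the examples. The upper bounds valid for all curved projections and Diophantine slopes are proved in Section \ref{S3}, the lower bounds in Section \ref{S4}, and the upper bounds with exponent $1$ in Section \ref{S5}.

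\section{The slopes and the curves}\label{S2}

\subsection{Simplifications}

From now on $\te\in[0,1]$, and $u_n=u_n(\te)=|\pi_\te K_n|\le2$. Since $\Ca_n+\te\Ca_n$ is covered by two translates of $\frac14(\Ca_{n-1}+4\te\Ca_{n-1})$,
\begin{equation}\label{rescale}
u_n(\te)\le\tfrac12u_{n-1}(4\te)\qquad(\te\le1/4).
\end{equation}

Let $\Sigma=\{0,1\}^2$. A word $w\in\Sigma^n$ determines the vector $\bar w=\sum_{l=1}^n4^{n-l}w_l$ and the square $4^{-n}(3\bar w+[0,1]^2)$. With $x_w=\pi_\te\bar w$, the projection of this square is $I_w=4^{-n}(3x_w+[0,1+\te])$. Define
$$f_n=\sum_{w\in\Sigma^n}1_{I_w},\qquad M_n=4^{-n}\#\{(w,w')\in\Sigma^n\times\Sigma^n:|x_w-x_{w'}|\le1\},$$
$$S_n(\xi)=4^{-n}\Big|\sum_{w\in\Sigma^n}e^{2\pi\ii x_w\xi}\Big|^2=\prod_{i=0}^{n-1}(1+\cos2\pi4^i\xi)(1+\cos2\pi4^i\te\xi).$$
For finite families $X,Y$ of reals, let $P_t(X,Y)$ count the pairs with $|x-y|\le t$. Sorting the points into intervals of length $t'$ and applying Cauchy--Schwarz gives
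\begin{equation}\label{pairs}
P_t(X,Y)\lesssim_{t,t'}P_{t'}(X,X)^{1/2}P_{t'}(Y,Y)^{1/2}.
\end{equation}
In particular $\|f_n\|_2^2\simeq M_n$. Fix an even smooth function $\psi$ that is positive on $(-1,1)$, vanishes elsewhere, and has $\hat\psi\ge0$. Applying Cauchy--Schwarz to $f_n$, and integrating $S_n$ against translates of $\hat\psi$, we get
\begin{equation}\label{basic}
u_n\gtrsim1/M_n,\qquad\int_IS_n\lesssim M_n\quad\text{for every unit interval }I.
\end{equation}

Curved maps are compared with linear ones as in \cite{CDT}. Let $Q$ be a square of generation $\lceil n/2\rceil$ and let $z\in Q$. On $Q$, the map $\Phi$ is within $O(4^{-n})$ of its affine approximation at $z$, and the affine image of $K_n\cap Q$ is a union of intervals of length $\gtrsim4^{-n}$. Hence
\begin{equation}\label{linearize}
|\Phi(K_n\cap Q)|\lesssim\mu(Q)\,u_{\lfloor n/2\rfloor}(\vartheta_\Phi(z)).
\end{equation}

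\subsection{Non-resonance}

The set $\Theta_\kappa$ is compact. It contains no rational $p/q$, because $4^jp$ and $4^jq$ have bounded weight. The next lemma, which is in the spirit of the Erd\H os--Kahane argument (see \cite{PSS}), gives the first assertion of Theorem \ref{sharp}.

\begin{lem}[Resonant slopes are rare]\label{rare}
For each $\eps>0$ there is $\kappa>0$ such that $[0,1]\setminus\Theta_\kappa$ is covered by intervals $J$ with $\sum|J|^\eps<\eps$.
\end{lem}

\begin{proof}
Use the intervals $|\te-p/q|<1/q$ with $0\le p\le q$ and $\wt(p)+\wt(q)<\kappa\log_4q$. If $4^{L-1}<q\le4^L$, then $L>1/\kappa$. Each of $p,q$ is determined by its residue modulo $4^{L+1}$, hence by a multiset of at most $\kappa L$ terms $\pm4^j$ with $j\le L$. There are at most $(5e/\kappa)^{\kappa L}$ such multisets. Finally, $\sum_{L>1/\kappa}(5e/\kappa)^{2\kappa L}(8\cdot4^{-L})^\eps\to0$ as $\kappa\to0$.
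\end{proof}

It follows that for an $s$-curved $\Phi$,
\begin{equation}\label{good}
G_\kappa=\{z\in K:\vartheta_\Phi(z)\in\Theta_\kappa\}\quad\text{satisfies}\quad\mu(G_\kappa)\to1\text{ as }\kappa\to0.
\end{equation}

We use non-resonance both in space and in frequency. For $v\in\Z^2$ put $\wt(v)=\wt(v_1)+\wt(v_2)$ and $|v|=\max|v_i|$. For an interval $J$ of integers put
$$B_J(\xi)=\sum_{i\in J}\big(\|4^i\xi\|^2+\|4^i\te\xi\|^2\big).$$

\begin{lem}[Two forms of non-resonance]\label{forms}
Let $\te\in\Theta_\kappa$ and $\sigma=\kappa/34$.
\begin{enumerate}
\item[(a)] If $v\in\Z^2\setminus\{0\}$ and $|\pi_\te v|\le4$, then $\wt(v)\ge\kappa\log_4|v|-C$.
\item[(b)] If $\xi\ne0$ and $j\ge0$, then $B_{[0,j)}(\xi)\ge\sigma\log_4(4^j|\xi|)-\log^+|\xi|-C$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a) we have $|v_2|\ge|v|-4$, and changing $v_1$ by at most $4$ makes $|\pi_\te v|<1$. Now apply the definition.

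For (b), let $\langle x\rangle$ be a nearest integer to $x$. Then $\langle x\rangle=\sum_{l\ge0}b_l4^l$, where the integers $b_l=\langle4^{-l}x\rangle-4\langle4^{-l-1}x\rangle$ satisfy $|b_l|\le\|4^{-l}x\|+4\|4^{-l-1}x\|$. Thus
$$\wt\langle x\rangle\le\sum b_l^2\le34\sum_{l\ge0}\|4^{-l}x\|^2.$$
So the vector $v=(-\langle4^j\te\xi\rangle,\langle4^j\xi\rangle)$ has weight at most $34(B_{[0,j)}(\xi)+\log^+|\xi|+C)$. Apply (a) to $v$ if $4^j|\xi|\ge1$. Otherwise there is nothing to prove.
\end{proof}

\subsection{Examples}

We deduce Corollary \ref{examples} from Theorem \ref{curved}. By Fubini's theorem, a strip of width $t$ has $\mu$-measure $\lesssim t^{1/2}$. For $\Phi_\alpha$, the set $\{\vartheta_\Phi\in J\}$ lies in four vertical strips of width $\lesssim|J|$. For $\arg(z-a)$ and $|z-a|$, on a square not containing $a$, it lies in four such strips through $a$. The same holds for $xy$, with $a=0$. So all these maps are $\frac12$-curved.

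If $a\notin K$, apply the theorem to each square of a generation that avoids $a$, after rescaling. If $a\in K$, then $K_n$ is covered by one square of generation $n$ together with three squares of each generation $j\le n$ at distance $\simeq4^{-j}$ from $a$. The constant in the upper bound depends only on the bounds for $\nabla\Phi$ and the constant in the definition of $s$-curved, and these are uniform after rescaling. The total in (3) and (4) is therefore $\lesssim4^{-n}+\sum_j4^{-j}(n-j+1)^{-1/44}\lesssim n^{-1/44}$. One square of generation $1$ gives the lower bound.

\section{The upper bound}\label{S3}

We follow the outline of \cite{NPV}, from which we take the stopping argument, the use of positivity, and the lower bound for the cosine product. A long projection forces $M_j$ to stay bounded for a long time, and this forces $S_j$ to concentrate near $\Z\cup\te^{-1}\Z$. In \cite{NPV} the concentration is excluded by integrating in $\te$. We exclude it for a fixed $\te$ by the large sieve.

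Fix $T\ge1$ and a depth $n$. For a half-open $4$-adic interval $J$ of length $4^{-j}$, $0\le j\le n$, let $W_J=\{w\in\Sigma^j:I_w\cap J\ne\emptyset\}$. Call $J$ a {\bf stopping interval} if it is maximal subject to $\#W_J>T$. Comparison with its parent shows that $\#W_J\le4T$. Let $\lambda$ be the total length of the stopping intervals.

\begin{lem}[Stacks]\label{stacks}
There is $p\in[T\lambda/15,1]$ such that $u_{kn+n'}\le5/T+(1-p)^ku_{n'}$ for all $k,n'\ge0$. Also, let $f_{w,m}$ be the part of $f_m$ coming from the words that begin with $w$. Then for $m\le n$,
\begin{equation}\label{stop}
\|f_m\|_2^2\le2T+\sum_J\Big\|\sum_{w\in W_J}f_{w,m}\Big\|_2^2,
\end{equation}
where $J$ runs over the stopping intervals of length at least $4^{-m}$.
\end{lem}

\begin{proof}
By the Vitali lemma, select stopping intervals of total length $\lambda'\ge\lambda/15$ whose closed dilates $5J$ are disjoint. Since $I_w\subset5J$ for $w\in W_J$, no word attached to a selected interval is a prefix of another. The squares of these words have total $\mu$-measure $p\ge T\lambda'$, and their projection has length at most $5\lambda'\le5p/T$. There remain $(1-p)4^n$ squares of generation $n$, each contributing at most $4^{-n}u_{n'}$ to $u_{n+n'}$. So $u_{n+n'}\le5p/T+(1-p)u_{n'}$, which we iterate. For \eqref{stop}, note that $f_m\le T$ outside the intervals in the sum, and that $\int f_m\le2$.
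\end{proof}

\begin{proof}[Proof of Theorem \ref{inverse}]
Put $T=10/\eps\ge5$, $k=\lceil480T\log T\rceil$ and $n_1=\lfloor n/k\rfloor$. Apply Lemma \ref{stacks} at depth $n_1$. From $10/T\le5/T+2e^{-pk}$ we get $pk\le\log T$, so $\lambda\le1/(32T^2)$. If $Y=\max_{m\le n_1}\|f_m\|_2^2$, then \eqref{stop} and self-similarity give $Y\le2T+16T^2\lambda Y$. Hence $Y\le4T$, and by \eqref{basic},
\begin{equation}\label{SI}
\int_IS_j\lesssim T\qquad(j\le n_1,\ |I|=1).
\end{equation}

Let $A$ be a large absolute constant, and choose $L$ with $AT\le2^L<2AT$. Define $R$ by $1/R=\min_{1\le q\le4^{L+1}}\|q\te\|$. We may assume $R<\infty$, and $R\ge4^{L+1}$ by Dirichlet's theorem. It suffices to prove $n_1\lesssim T^9R^4$, since then $n\lesssim T^{11}R^4$. We may therefore assume $n_1\ge4\log_4R+4$.

Let $P(\xi)=\prod_{i\ge1}\cos^2(\pi4^{-i}\xi)$ and $U(\xi)=P(\xi)P(\te\xi)$. Then $4^jU(4^j\xi)=S_j(\xi)U(\xi)$, so $\int_0^{4^{n_1}}U\lesssim T$ by \eqref{SI}. The intervals $[4^j/2,4^jR]$ have overlap $\lesssim\log R$. Thus some $j\in[L,n_1-\log_4R]$ satisfies
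\begin{equation}\label{flux}
\int_{1/2}^RS_jU\lesssim\frac{T\log R}{n_1}.
\end{equation}
On the other hand, the Fourier transform of $(1-|\xi|/R)_+$ is nonnegative. Keeping only the terms $w=w'$ in $S_j$, we obtain $\int_0^RS_j\ge R/2$.

Let $Z$ be the part of $[0,R]$ within $4^{1-L}$ of $\Z\cup\te^{-1}\Z$. We claim that $\int_ZS_j\lesssim R/A$. Put $D(y)=\sum_be^{2\pi\ii by}$, where $b$ runs over the $2^L$ integers in $[0,4^L)$ with base $4$ digits $0$ and $1$. We have $S_j(\xi)=S_L(\xi)S_{j-L}(4^L\xi)$ and $S_L(\xi)\le\min(|D(\xi)|^2,|D(\te\xi)|^2)$. By \eqref{SI},
$$\int_ZS_j\lesssim T4^{-L}\sum_{\rho\in\{\te,1/\te\}}\ \sum_{0\le h\le R+1}\ \sup_{|t|\le4^{1-L}}|D(\rho h+t)|^2.$$
For either $\rho$, the numbers $\rho b$ are $1/R$-separated modulo $1$, by the definition of $R$ and because $1/4\le\te\le1$. The large sieve inequality \cite{Mo} therefore gives
$$\sum_{0\le h\le R+1}\Big|\sum_bc_be^{2\pi\ii\rho bh}\Big|^2\lesssim R\sum_b|c_b|^2.$$
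Expand $e^{2\pi\ii bt}$ in its Taylor series, apply this inequality with $c_b=(4^{-L}b)^l$, and sum in $l$ by Minkowski's inequality. The result is $\int_ZS_j\lesssim T4^{-L}R2^L\le R/A$, as claimed.

Also $\int_0^{1/2}S_j\lesssim T\le R/A$. So for large $A$, the integral of $S_j$ over $[1/2,R]\setminus Z$ is at least $R/4$. Since $P(\xi)\ge P(\xi)P(2\xi)=(\sin\pi\xi/\pi\xi)^2$, on this set we have $U\gtrsim4^{-4L}R^{-4}\simeq T^{-8}R^{-4}$. Now \eqref{flux} yields $n_1\lesssim T^9R^3\log R$.
\end{proof}

\begin{proof}[Proof of the first upper bound in Theorem \ref{curved}]
Let $\nu$ be a measure with $\nu(J)\lesssim|J|^s$ for all intervals. By Theorem \ref{inverse},
$$\nu\{\te\in[\tfrac14,1]:u_n(\te)\ge\eps\}\lesssim\sum_{q\le C\eps^{-2}}q\Big(\frac{\eps^{-3}n^{-1/4}}q\Big)^s\lesssim\eps^{-4-s}n^{-s/4}.$$
Taking $\eps=n^{-s/(20+4s)}$ gives $\int_{[1/4,1]}u_n\,d\nu\lesssim\eps$. The image of $\nu$ under multiplication by $4^l$ satisfies the same hypothesis. So by \eqref{rescale}, the range $(4^{-l-1},4^{-l}]$ contributes $\lesssim2^{-l}\eps$ for $l\le n/2$, and the smaller slopes contribute $\lesssim2^{-n/2}$. Hence $\int_{[0,1]}u_n\,d\nu\lesssim\eps$. Finally, \eqref{linearize} gives $|\Phi(K_n)|\lesssim\int u_{\lfloor n/2\rfloor}\,d\nu$, where $\nu$ is the image of $\mu$ under $\vartheta_\Phi$.
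\end{proof}

\section{The lower bound}\label{S4}

In this section $\te\in\Theta_\kappa$, $\delta=\kappa/5$, and all constants may depend on $\kappa$. By \eqref{basic}, we need to bound the number of overlapping pairs of squares. We show that once two squares have separated, the normalized number of overlaps between their descendants settles down exponentially fast. Each generation then adds a bounded amount to $M_n$.

Let $\E_m$ be the set of vectors $v=\sum_{l=1}^m4^{m-l}v_l$ with digits $v_l\in\{-1,0,1\}^2$. The digits are determined by $v$. Let $N(v)$ be the total number of their nonzero entries. Exactly $4^m2^{-N(v)}$ pairs of words of length $m$ have $\bar w-\bar w'=v$. The overlaps between the descendants of two squares at offset $d$ are counted by
$$g_m(d)=\sum_{v\in\E_m}2^{-N(v)}\psi(4^md+\pi_\te v).$$
This function is supported in $[-1,1]$, and
\begin{equation}\label{grec}
g_{m+1}(d)=\sum_{v\in\E_1}2^{-N(v)}g_m(4d+\pi_\te v),\qquad\hat g_m(\xi)=4^{-m}\hat\psi(4^{-m}\xi)S_m(4^{-m}\xi)\ge0.
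\end{equation}
In particular $0\le g_m\le g_m(0)\simeq M_m$.

\begin{defn}[Sparse offsets]
A number $d$ is {\em $m$-sparse} if $|4^md+\pi_\te v|\le1$ for some $v\in\E_m$ with $N(v)\le\delta m$.
\end{defn}

\begin{prop}[Exponential convergence]\label{key}
There is $c>0$ such that $|g_{m+1}(d)-g_m(d)|\lesssim e^{-cm}$ whenever $d$ is not $m$-sparse.
\end{prop}

Taking absolute values on the Fourier side gives neither growth nor decay here. To gain, we give each nonzero digit a complex weight $\zeta$ with $|\zeta-1|=r$. We shall see that this costs only $e^{O(r^{9/8}m)}$ on the Fourier side. On an arc where $|\zeta|<1$ it saves $e^{-c\delta rm}$ in space, since $d$ is not sparse. Subharmonicity carries the saving to $\zeta=1$.

\subsection{The Fourier side}

Let $r>0$ be sufficiently small in terms of $\kappa$, let $\beta=r^{1/8}$, and let $|\zeta-1|\le r$. All estimates are uniform in $\zeta$. Put
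$$a(y)=|1+\zeta\cos2\pi y|+r^2,\qquad\Pi_J(\xi)=\prod_{i\in J}a(4^i\xi)a(4^i\te\xi).$$
Since $a(y)\le2\cos^2\pi y+2r\le2\exp(r-4\|y\|^2)$,
\begin{equation}\label{point}
\Pi_J\le4^{|J|}\exp(2r|J|-4B_J).
\end{equation}
Since $\log a$ is Lipschitz, $\prod_{i<j}a(4^iy)$ varies by a factor $O_r(1)$ on intervals of length $4^{-j}$. We refer to this as bounded distortion.

\begin{lem}[The integral over the circle]\label{circle}
We have $\int_0^1\prod_{i=0}^{m-1}a(4^iy)\,dy\le2e^{25r\beta m}$.
\end{lem}

\begin{proof}
The integral equals $\int\mathcal T^m1$, where $\mathcal Th(y)=\frac14\sum_{4x=y}a(x)h(x)$ on $\R/\Z$. For $t\ge0$ and complex $|z|\le r$ we have $|t+z|\le t+\operatorname{Re}z+\min(2r,r^2/2t)$. Take $t=1+\cos2\pi x$ and $z=(\zeta-1)\cos2\pi x$. If $4x=y$, then $t\ge8\|x-\frac12\|^2\ge\|y\|^2/2$. The four cosines sum to zero, so
$$\mathcal T1\le1+r^2+2rV,\qquad V(y)=\min\big(1,\beta\|y\|^{-1/4}\big).$$
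One preimage of $y$ has $\|x\|=\|y\|/4$, and the other three have $\|x\|\ge1/8$. As $a\le2.1$, this gives $\mathcal TV\le\frac34V+3\beta$. Thus $h=1+8rV$ satisfies $1\le h\le2$ and $\mathcal Th\le(1+25r\beta)h$.
\end{proof}

To pass from the torus to a line of slope $\te$, we use the following case of \cite[Theorem 6.6 and Lemma 1.7]{Sh}. As in \cite{JR}, we apply it to long blocks of digits.

\begin{thms}[Shmerkin]
Let $Q\ge2$, and let $t_1,t_2,\dots$ be independent and identically distributed on a finite subset of $\R$, each value having probability at most $1/Q$. Suppose that for some $c>0$ and infinitely many $n$, distinct sequences of values give sums $\sum_{l\le n}t_lQ^{-l}$ at least $c^n$ apart. Then for every $\eps>0$, the sum $\sum_{l\ge1}t_lQ^{-l}$ lies in any interval $J$ with probability $\lesssim_\eps|J|^{1-\eps}$.
\end{thms}

\begin{lem}[The truncated integral over a line]\label{line}
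Let $k\ge k_0(r)$. For every unit interval $I$ and every $n$,
$$\int_I\prod_{l=0}^{n-1}\min\big(4^k,\Pi_{[lk,(l+1)k)}\big)\lesssim_{r,k}e^{52r\beta kn}.$$
\end{lem}

\begin{proof}
Let $Q=4^k$ and $F(y)=\min\big(Q,\prod_{i<k}a(4^iy_1)a(4^iy_2)\big)$. Give each of the $Q^2$ closed $Q$-adic squares $S\subset[0,1]^2$ of level one the mass $F^*(S)=\max(1,\sup_SF)$. Let $\Lambda$ be the average of these masses. By bounded distortion and Lemma \ref{circle}, $1\le\Lambda\le e^{51r\beta k}$ for large $k$. Extend $F^*$ multiplicatively over the digits to squares of level $n$, and put
$$Z_n=Q^{-n}\max_\ell\sum_{S\cap\ell\ne\emptyset}F^*(S),$$
where $S$ has level $n$ and $\ell$ is a line of slope $\te$. The integral in the lemma is $\lesssim Z_n$.

The probabilities $F^*(S)/(Q^2\Lambda)$ are at most $1/Q$. Project the corresponding self-similar measure by $y\mapsto y_2-\te y_1$. The separation hypothesis holds whenever $[Q^n,Q^{n+1})$ contains a continued fraction denominator of the irrational number $\te$, since then $\|q\te\|\ge Q^{-n-1}/2$ for $0<q<Q^n$. The squares meeting $\ell$ project into an interval of length $O(Q^{-n})$. Shmerkin's theorem therefore gives $Z_n\lesssim_{\eps,\te,\zeta,k}Q^{\eps n}\Lambda^n$.

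So for each $(\te,\zeta)$ there is an $n$ with $Z_n<e^{52r\beta kn}$. This inequality persists nearby, because $Z_n$ is upper semicontinuous in $(\te,\zeta)$. Since $Z_{n+n'}\le Z_nZ_{n'}$ and the parameters range over a compact set, the uniform bound follows.
\end{proof}

For $J=[i,j)$ and a function $h\ge0$, define
$$\|h\|_J=\sup_I4^{i-j}\sum_{I'\subset I}\sup_{I'}h,$$
where $I$ and $I'$ are $4$-adic intervals of lengths $4^{-i}$ and $4^{-j}$. Suppose that the intervals $J$ partition $[0,m)$. Integrating from the finest scale upward shows that, on any $4$-adic unit interval $I$,
\begin{equation}\label{glue}
\int_I\prod_Jh_J\le\prod_J\|h_J\|_J.
\end{equation}
By \eqref{point}, the truncation in Lemma \ref{line} loses at most $e^{2rk}$ per block. Taking $k=k_0(r)$, rescaling, and using bounded distortion, we obtain
\begin{equation}\label{crude}
\|\Pi_J\|_J\le C_re^{3r|J|}.
\end{equation}
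This loss is linear in $r$, which is too much. Non-resonance removes it.

\begin{lem}[The full integral over a line]\label{full}
We have
$$\int_\R\min(|\xi|,|\xi|^{-2})\,\Pi_{[0,m)}(\xi)\,d\xi\lesssim_re^{54r\beta m}.$$
\end{lem}

\begin{proof}
Let $k$ be large in terms of $r$. We may assume that $m$ is a large multiple of $k$. By \eqref{crude}, the points with $|\log|\xi||>3rm$ contribute $O_r(1)$. It remains to bound the integral of $\Pi_{[0,m)}$ over the other points of a $4$-adic unit interval $I$.

Call a block $J=[lk,(l+1)k)\subset[0,m)$ {\bf quiet} for $\xi$ if $B_J(\xi)\le rk$. By \eqref{point}, truncation affects only quiet blocks. So by Lemma \ref{line}, the points with at most $\beta m/k$ quiet blocks contribute $\lesssim e^{2r\beta m}e^{52r\beta m}$.

Suppose that $\xi$ has more than $\beta m/k$ quiet blocks, and put $\tau=\sigma/10\ge2r$. We select disjoint intervals as follows. Let $j$ be the right endpoint of the last quiet block. Take the largest $i\in[0,j-k]$ with $B_{[i,j)}(\xi)\ge\tau(j-i)$, select $[i,j)$, and repeat with the quiet blocks contained in $[0,i)$. Stop when no quiet block remains or no such $i$ exists. In the latter case $B_{[0,j)}(\xi)<\tau j$, and Lemma \ref{forms}(b) gives $j\le C(1+rm)\le\beta m/2$. Every quiet block lies in this last interval $[0,j)$, lies in a selected interval, or straddles the left endpoint of one. The selected intervals are longer than $k$, so their total length is at least $\beta m/4$.

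Let $J=[i,j)$ be selected, and put $\ell=j-i$ and $h=j-\lfloor\ell/2\rfloor$. Then $B_{[h,j)}(\xi)\le\tau\ell/2$. This follows from the maximality of $i$ if $h\le j-k$, and from quietness otherwise. Using maximality once more, we see that $\xi$ belongs to
$$E_J=\{B_J\le\tau\ell+1,\ B_{[i,h)}\ge\tau\ell/2\}.$$
If $\xi,\xi'\in E_J$ and $|\xi-\xi'|\le4^{-i}$, then $B_J(\xi-\xi')\le4\tau\ell+4$. Lemma \ref{forms}(b), applied to $4^i(\xi-\xi')$, gives
$$\log_4(4^j|\xi-\xi'|)\le0.4\ell+C\le\lfloor\ell/2\rfloor.$$
So within a $4$-adic interval of length $4^{-i}$, the set $E_J$ meets at most two $4$-adic intervals of length $4^{-h}$. We use \eqref{point} on $[i,h)$ and \eqref{crude} on $[h,j)$ to conclude that
$$\|1_{E_J}\Pi_J\|_J\le2C_re^{(3r-2\tau)\ell}.$$

At most $m/k$ intervals are selected, so there are at most $(ek)^{2m/k}$ possible selections. For each one apply \eqref{glue}, with the last bound on the selected intervals and \eqref{crude} on the gaps. The total contribution is at most
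$$(ek)^{2m/k}(2C_r)^{2m/k+1}e^{3rm-\tau\beta m/2}.$$
The constant $C_r$ does not depend on $k$. For large $k$ this is $\lesssim_re^{4rm-\tau\beta m/2}\le1$, since $r$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
The function $\chi=g_1-g_0$ is smooth, is supported in $[-1,1]$, and has mean zero. Thus $|\hat\chi(\xi)|\lesssim\min(|\xi|,|\xi|^{-2})$. Consider the polynomial
\begin{align*}
H(\zeta)&=\sum_{v\in\E_m}(\zeta/2)^{N(v)}\chi(4^md+\pi_\te v)\\
&=\int\hat\chi(\xi)e^{2\pi\ii4^md\xi}\prod_{i<m}(1+\zeta\cos2\pi4^i\xi)(1+\zeta\cos2\pi4^i\te\xi)\,d\xi.
\end{align*}
We have $H(1)=g_{m+1}(d)-g_m(d)$. By Lemma \ref{full}, $|H|\lesssim_re^{54r\beta m}$ on the circle $|\zeta-1|=r$.

Majorize $|\chi|$ by a smooth bump, and use the same Fourier formula together with \eqref{crude}, for $\zeta=1$ and with $r^2$ in place of $r$. This gives $\sum_v2^{-N(v)}|\chi(4^md+\pi_\te v)|\lesssim_re^{3r^2m}$. As $d$ is not $m$-sparse, every nonzero term has $N(v)>\delta m$. On a quarter of the circle we have $|\zeta|\le e^{-r/2}$, and there $|H|\lesssim_re^{3r^2m-\delta rm/2}$. Since $\log|H|$ is subharmonic,
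$$\log|H(1)|\le O_r(1)+(54\beta-\delta/8)rm.$$
It remains to fix $r$ so small that $54\beta<\delta/8$.
\end{proof}

\subsection{Counting pairs}

With \eqref{basic}, the following corollary gives the lower bound in Theorem \ref{sharp}.

\begin{cor}[Linear growth]\label{growth}
For $m\ge1$ we have $\|f_m\|_2^2\simeq M_m\simeq g_m(0)\simeq m$.
\end{cor}

\begin{proof}
By \eqref{grec}, $g_{m+1}(0)-g_m(0)=\sum_{v\in\E_1\setminus\{0\}}2^{-N(v)}g_m(\pi_\te v)$. If one of these offsets $\pi_\te v$ were $m$-sparse, there would be a vector $v'$ with $|v'|\ge4^m/2$, $|\pi_\te v'|\le1$ and $\wt(v')\le\delta m+2$. For large $m$ this contradicts Lemma \ref{forms}(a). By Proposition \ref{key}, the increments converge exponentially fast, uniformly on $\Theta_\kappa$, to a continuous function $\gamma(\te)\ge0$. So $g_m(0)=\gamma(\te)m+O(1)$. If $\gamma(\te)=0$, then $\inf u_n(\te)>0$ by \eqref{basic}, and $\te$ is rational by \eqref{rescale} and Theorem \ref{inverse}. Hence $\gamma$ has a positive minimum on $\Theta_\kappa$.
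\end{proof}

For curved maps we need this count to survive a polynomially small error in every generation. Call a family of reals $(y_w)$, indexed by all finite words, an {\bf $\eta$-array} if
$$|y_{wb}-4y_w-\pi_\te b|\le\eta\qquad(b\in\Sigma).$$
Thus $(x_w)$ is a $0$-array, and the descendants of any word in an $\eta$-array form an $\eta$-array. Define $M_j(y)$ as we defined $M_j$. Let $M_j^*=M_j^*(\eta)\le4^j$ be the supremum of $M_i(y)$ over $i\le j$ and all $\eta$-arrays.

\begin{lem}[Sparse offsets are rare]\label{sparse}
Let $L$ be large and $\eta\le4^{-3L}$. For every $\eta$-array,
$$4^{-j}\#\{(w,w')\in\Sigma^j\times\Sigma^j:w\ne w',\ y_w-y_{w'}\text{ is $L$-sparse}\}\lesssim j^22^{-\delta L}(M_j^*)^2.$$
\end{lem}

\begin{proof}
Take such a pair. For $l\le j$ let $v_l=w_l-w'_l$ and $d_l=y_{w|l}-y_{w'|l}$, where $w|l$ is the prefix of length $l$. Let $v_{j+1},\dots,v_{j+L}$ be the digits of a vector witnessing sparsity, and continue with $d_l=4d_{l-1}+\pi_\te v_l$. Then $|d_l-4d_{l-1}-\pi_\te v_l|\le2\eta$ for all $l$. Backward induction from $l=j+L$ gives $|d_l|\le1$. Write $N(i,h]$ for the number of nonzero entries of $v_{i+1},\dots,v_h$. If $h-L\le i<h\le j$, then
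\begin{equation}\label{orbit}
v=\sum_{i<l\le h+L}4^{h+L-l}v_l\quad\text{satisfies}\quad|4^{h+L-i}d_i+\pi_\te v|\le2.
\end{equation}

Let $i_0<j$ be the length of the common prefix of $w$ and $w'$, so that $d_{i_0}=0$. Let $h\le j$ be the least integer greater than $i_0$ with $N(h,h+L]\le\delta L$, and put $i_1=\max(i_0,h-L)$. We claim that $N(i_1,h]\ge\delta L$. If $i_1>i_0$, this follows from the minimality of $h$. If $i_1=i_0$ and the claim fails, then \eqref{orbit} with $i=i_0$ gives a vector with $|\pi_\te v|\le2$, $|v|\ge4^L/2$ and $\wt(v)\le2\delta L$. This contradicts Lemma \ref{forms}(a). So we may choose $i\in[i_1,h)$ with
$$\delta L\le N(i,h]\le\delta L+2.$$

There are at most $j^2$ choices for $(i,h)$, and at most $4^iM_j^*$ for the pair of prefixes of length $i$. These choices determine $v_{i+1},\dots,v_h$. Indeed, two different strings would give vectors $v,\tilde v$ in \eqref{orbit} with $|\pi_\te(v-\tilde v)|\le4$, $|v-\tilde v|\ge4^L/3$ and $\wt(v-\tilde v)\le4\delta L+4$. Since $4\delta<\kappa$, this again contradicts Lemma \ref{forms}(a). Hence the prefixes extend to length $h$ in at most $4^{h-i}2^{-\delta L}$ ways. By \eqref{pairs}, each extension has $\lesssim4^{j-h}M_j^*$ continuations with $|d_j|\le1$. Multiplying these counts proves the lemma.
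\end{proof}

\begin{prop}[Stability]\label{stable}
There is $A>0$ such that $M_n^*(\eta)\lesssim n$ whenever $n\ge2$ and $\eta\le n^{-A}$.
\end{prop}

\begin{proof}
We may assume that $n$ is large. Let $L=\lceil A'\log n\rceil$ with $A'$ large, and take $A$ so that $\eta\le4^{-3L}$. For an $\eta$-array put
$$\Gamma_j=4^{-j}\sum_{w,w'\in\Sigma^j}g_L(y_w-y_{w'})=4^{-j}\int\hat g_L(\xi)\Big|\sum_we^{2\pi\ii y_w\xi}\Big|^2d\xi.$$
By \eqref{grec}, $\hat g_L\gtrsim(1-4|\xi|)_+$ uniformly in $L$. The Fourier transform of the right side is nonnegative, and it is $\gtrsim1$ on $[-1,1]$. So $M_j(y)\lesssim\Gamma_j$. Also $\Gamma_0\lesssim L$ by Corollary \ref{growth}.

Only the children of pairs with $|y_w-y_{w'}|\le1$ contribute to $\Gamma_{j+1}$. Since $|g_L'|\lesssim16^L$, the recursion \eqref{grec} gives
$$\Gamma_{j+1}-\Gamma_j=4^{-j}\sum_{w,w'\in\Sigma^j}(g_{L+1}-g_L)(y_w-y_{w'})+O(4^{-L}M_j^*).$$
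The terms $w=w'$ contribute $O(1)$, by the proof of Corollary \ref{growth}. For offsets that are not $L$-sparse we use Proposition \ref{key}. For the remaining terms we use $g_{L+1}\lesssim L$ and Lemma \ref{sparse}. Thus
$$\Gamma_{j+1}-\Gamma_j\lesssim1+e^{-cL}M_j^*+Lj^22^{-\delta L}(M_j^*)^2.$$
If $j<n$ and $M_j^*\le n^2$, then this increment and all earlier ones are $\lesssim1$, provided $A'$ is large. Then $M_{j+1}^*\le C(L+n)\le n^2$. Induction on $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{curved}]
By \eqref{good}, fix $\kappa$ with $\mu(G_\kappa)\ge1/2$. We claim that the following holds for a large constant $A$ and all $m\ge2$.

\smallskip
{\em Let $Q$ be a square of generation $l\ge A\log m$ that meets $G_\kappa$, and let $j\le m$. Any family of at least $4^j/2$ squares of generation $l+j$ in $Q$ contains $\gtrsim4^j/m$ squares with disjoint images under $\Phi$.}
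\smallskip

Pick $z\in Q\cap G_\kappa$. After a symmetry of $Q$, we have $\nabla\Phi(z)=t(1,\te)$ with $t\simeq1$ and $\te\in\Theta_\kappa$. Let $z_w$ be the lower left corner of the subsquare of $Q$ labelled by $w$. By the mean value theorem, $y_w=4^{l+|w|}\Phi(z_w)/(3t)$ is an $\eta$-array with $\eta\lesssim4^{-l}$. Two squares with intersecting images have $|y_w-y_{w'}|\lesssim1$. By Proposition \ref{stable} and \eqref{pairs} there are $\lesssim m4^j$ such pairs. The claim follows from Tur\'an's theorem on independent sets.

For large $n$, let $l_1=\lceil A\log n\rceil$ and $l_2=\lceil A\log l_1\rceil$. In some square of generation $l_2$, at least half of the squares of generation $l_1$ meet $G_\kappa$. By the claim with $m=l_1$, we can choose $\gtrsim4^{l_1-l_2}/l_1$ of these with disjoint images. By the claim with $m=n$, each chosen square contains $\gtrsim4^{n-l_1}/n$ squares of generation $n$ with disjoint images. Each of those images has length $\gtrsim4^{-n}$. Therefore
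$$|\Phi(K_n)|\gtrsim\frac{4^{-l_2}}{l_1n}\gtrsim n^{-1}(\log n)^{-C}.\qedhere$$
\end{proof}

\section{The upper bound with exponent one}\label{S5}

Corollary \ref{growth} alone would allow the overlaps to be concentrated in a few very tall stacks. Proposition \ref{key} rules this out, because a stack whose offsets are not sparse cannot grow much.

\begin{proof}[Proof of the upper bound in Theorem \ref{sharp}]
Let $n$ be large, let $L=\lceil A\log n\rceil$ with $A$ large, and put $T=n/L$. We use \eqref{stop} with $m=n$. If $w,w'\in W_J$ and $|J|=4^{-j}$, then
$$\int f_{w,n}f_{w',n}\lesssim|J|\,g_{n-j}(x_w-x_{w'}).$$
We always have $g_{n-j}\lesssim n$. If $d$ is not $m$-sparse for any $m\ge L$, then Proposition \ref{key} and Corollary \ref{growth} give $g_m(d)\lesssim L$ for every $m$. We count the other pairs $w\ne w'$ by Lemma \ref{sparse} with $\eta=0$, where $M_j^*\lesssim n$, and sum over $j\le n$ and $m\ge L$. Each pair belongs to at most three sets $W_J$. Altogether,
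$$n\lesssim\|f_n\|_2^2\lesssim T+\lambda(Tn+T^2L)+n^62^{-\delta L}.$$
The first and last terms on the right are $o(n)$, and $T^2L=Tn$. Hence $\lambda T\gtrsim1$. By Lemma \ref{stacks} there is $p_0=p_0(\kappa)\in(0,1)$ such that
$$u_{(k+1)n}\le5L/n+(1-p_0)^ku_n\qquad(k\ge1).$$
Fix $k$ with $(k+1)(1-p_0)^k\le1/2$. Then $b_n=nu_n/\log n$ satisfies $b_{(k+1)n}\le C+b_n/2$ for large $n$, so it is bounded along a geometric progression. Since $u_n$ is nonincreasing, $b_n$ is bounded.
\end{proof}

The last assertion of Theorem \ref{curved} follows from this bound, \eqref{linearize} and \eqref{good}, with $G=G_\kappa$.

\begin{proof}[Proof of Theorem \ref{exact}]
Restrict $\alpha$ to a bounded interval. If $\vartheta_{\Phi_\alpha}(K)\subset\Theta_\kappa$ for some $\kappa$, then \eqref{linearize} and Theorem \ref{sharp} give $|\Phi_\alpha(K_n)|\lesssim n^{-1}\log n$. Otherwise, for each $\eps$, the set $\vartheta_{\Phi_\alpha}(K)$ meets one of the intervals $J$ of Lemma \ref{rare}. For a given $J$, such $\alpha$ lie within $O(|J|)$ of four translates of $\Ca$, so they are covered by $O(|J|^{-1/2})$ intervals of length $|J|$. Hence the exceptional set has dimension at most $1/2+\eps$ for every $\eps$.

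For the second statement, choose $t_0$ with $\varphi'(t_0)=-1/2$, and let $\alpha\in\Ca-t_0$. There are $2^l$ squares $Q$ of generation $l$ that meet the line $x=\alpha+t_0$. On each of them $\nabla\Phi_\alpha=(\frac12,1)+O(4^{-l})$. The linear map with gradient $(\frac12,1)$ sends a square and the union of its four children to the same interval. So replacing a square of generation $j$ in $Q$ by its children removes a set of length $O(4^{-l-j})$ from the image under $\Phi_\alpha$. Summing over these squares and over $j$ gives
$$|\Phi_\alpha(K_n\cap Q)|\ge4^{-l}(1-Cn4^{-l}).$$
Take the least $l$ with $4^l\ge2Cn$. The images of the squares $Q$ have length at most $2\cdot4^{-l}$ and differ by translations of at least $3\cdot4^{-l}$, so they are disjoint. Hence $|\Phi_\alpha(K_n)|\ge2^{-l-1}\gtrsim n^{-1/2}$.
\end{proof}

\end{document}
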